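\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\mus}{\mu^*}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\md}{\mathbf{D}}
\newcommand{\me}{\mathbf{E}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\mh}{\mathbf{H}}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\my}{\mathbf{Y}}
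\newcommand{\mz}{\mathbf{Z}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\ms}{\boldsymbol{\Sigma}}
\newcommand{\mpi}{\boldsymbol{\Pi}}
\newcommand{\ata}{\mathbf{A}^\top\mathbf{A}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\KFC}{\mathsf{KyFanCuts}}

\title{List-Decodable Mean Estimation\\ for Every Covariance and in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In list-decodable mean estimation, an $\alpha$ fraction of $n$ points in $\R^d$ comes from a distribution with covariance $\ms$, and we must output $O(1/\alpha)$ candidates, one of which is close to its mean. Diakonikolas, Kane, Kongsgaard, Li and Tian obtained Euclidean error $O(\sigma/\sqrt\alpha)$ in time $\tO(nd/\alpha+\alpha^{-6})$, given a bound $\ms\preceq\sigma^2\id$. We strengthen this theorem in two directions.

First, we determine the optimal error for every covariance. It is $\Theta(\sqrt{\lambda_1+\dots+\lambda_{\lceil1/\alpha\rceil}})$, where $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $\ms$. Our algorithm attains it in time $\tO(nd+\alpha^{-2})$ with no information about $\ms$, and our lower bound holds even when $\ms$ is known.

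Second, we obtain error $O(\sigma/\sqrt\alpha)$ in every norm for which a direction of largest variance can be approximated, where $\sigma^2$ now bounds the variance along dual unit vectors. This answers a question of Steinhardt, Charikar and Valiant, and removes their strong convexity hypothesis. For $\ell_p$ with $p\in[1,2]\cup\{\infty\}$ the runtime is $\tO(nd)$.

Both algorithms partition the data by random hyperplane cuts, and both rest on one short martingale argument.
\end{abstract}

\section{Introduction}

When most of a dataset is adversarial, no single estimate of the mean of the remaining points can be reliable. List-decodable learning \cite{CSV17} asks for a short list of estimates instead. We receive $n$ points in $\R^d$, of which $\alpha n$ are independent draws from a distribution with mean $\mus$ and covariance $\ms$. We must return $O(1/\alpha)$ vectors, one of which is close to $\mus$. The problem contains the estimation of the component means of a mixture whose weights are at least $\alpha$.

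The main theorem of \cite{DKKLT21} assumes a known bound $\ms\preceq\sigma^2\id$ and $n=\Omega(d/\alpha)$. It gives Euclidean error $O(\sigma/\sqrt\alpha)$ in time $\tO(nd/\alpha+\alpha^{-6})$. The same authors later reached time $O(n^{1+\eps_0}d)$ for any fixed $\eps_0>0$, with error $O(\sigma\log(1/\alpha)/\sqrt\alpha)$ \cite{DKKLT22}.

The rate $\sigma/\sqrt\alpha$ is optimal when $\ms=\sigma^2\id$ and $d\ge1/\alpha$ \cite{DKS18}. However, it depends only on the top eigenvalue of $\ms$, and the spectrum of a dataset is seldom flat. It is also specific to $\ell_2$, whereas a task such as learning a discrete distribution calls for $\ell_1$. For general norms, the efficient algorithm of \cite{SCV18} needs strong convexity and has error of order $\sigma/\alpha$. We therefore ask:
\begin{center}
\emph{What is the optimal error for a given covariance, or in a given norm,\\ and can it be attained in nearly-linear time?}
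\end{center}

\subsection{Our results}

Write $\norm{\ms}_k$ for the Ky Fan norm, the sum of the $k$ largest eigenvalues of $\ms$. Our first result settles the Euclidean rate for every $\ms$.

\begin{theorem}[informal, cf.\ Theorems~\ref{thm:euclid} and~\ref{thm:lower}]\label{thm:inf1}
Let $\alpha\in(0,\frac12]$ and $n=\Omega(d/\alpha)$. Given only the data and $\alpha$, there is an algorithm that outputs $O(1/\alpha)$ vectors, one of which with high probability satisfies
\[\norm{\hat\mu-\mus}_2=O\Big(\sqrt{\norm{\ms}_{\lceil1/\alpha\rceil}}\Big).\]
It runs in time $\tO(nd+\alpha^{-2})$. For every $\ms$, $\alpha$ and $n$, this error is optimal up to a constant over distributions with covariance at most $\ms$, among algorithms with list size $O(1/\alpha)$.
\end{theorem}

Since $\norm{\ms}_k\le k\norm{\ms}_{\rm op}$, Theorem~\ref{thm:inf1} implies the main theorem of \cite{DKKLT21}, and the gain can be polynomial. For $\ms=\operatorname{diag}(1,\alpha,\dots,\alpha)$ our error is $O(1)$. The earlier bound is $O(1/\sqrt\alpha)$, and a random inlier has error about $\sqrt{1+\alpha d}$. The runtime is $\tO(nd)$ whenever $1/\alpha\le d^2$.

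For a norm $\norm\cdot$ with dual $\norm\cdot_*$, let $\Phi(\ms)=\max_{\norm v_*\le1}v^\top\ms v$. Approximating this maximum is the analog of PCA in that norm.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:norm}]\label{thm:inf2}
Let $n=\Omega(d/\alpha)$ and $\sigma^2=\Phi(\ms)$, which is unknown. In any norm for which $\Phi$ has a $\kappa$-approximation oracle, a polynomial-time algorithm outputs $O(1/\alpha)$ vectors, one of which with high probability satisfies
\[\norm{\hat\mu-\mus}=O\big(\sigma\sqrt{\kappa/\alpha}\big).\]
For $\ell_p$ with $p\in[1,2]\cup\{\infty\}$, error $O(\sigma/\sqrt\alpha)$ is attained in time $\tO(nd)$, with a constant independent of $p$.
\end{theorem}

With such an oracle, \cite{SCV18} obtained error $O(\sigma\sqrt\kappa/(\alpha\sqrt\gamma))$ in $\gamma$-strongly convex norms, and left the rate $1/\sqrt\alpha$ open. The norms $\ell_1$ and $\ell_\infty$ are not strongly convex. In Section~\ref{sec:lower} we show that $\sigma/\sqrt\alpha$ is optimal in every norm of sufficiently large dimension, and that the ability to evaluate the norm cannot replace the oracle.

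We leave three points open. We do not remove the term $\alpha^{-2}$ from Theorem~\ref{thm:inf1} when $1/\alpha>d^2$. We do not determine the rate for each individual $\ms$ in non-Euclidean norms. For $\ell_p$ with $2<p<\infty$, the oracle must approximate a $2\to p$ operator norm, for which no efficient constant-factor algorithm is known (see \cite{HT26}). We have not tried to optimize constants.

\subsection{Related work}

\textbf{List-decodable estimation.} The first efficient algorithm is due to \cite{CSV17}, and the multifilter was developed in \cite{DKS18,DKK20,DKKLT22}. Error $O(\sigma/\sqrt\alpha)$ in time $\tO(nd\cdot\operatorname{poly}(1/\alpha))$ was obtained in \cite{CMY20}. Unknown scales are treated in polynomial time, for clustering, in \cite{DKLP25}. Ky Fan norms are a tool in \cite{CMY20,DKKLT21,DKLP25}, whose guarantees are stated in terms of $\sigma$. It is plausible that the method of \cite{CMY20} can be adapted to give the error of Theorem~\ref{thm:inf1}, with a $\operatorname{poly}(1/\alpha)$ overhead in time.

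\textbf{Ideas that we use.} From \cite{DKKLT21} we take the use of the square root of the remaining mass, and the separate treatment of the top $O(1/\alpha)$ directions. From \cite{DKKLT22} we take Schatten-norm potentials combined with sketching. Random threshold cuts come from explainable clustering \cite{EMN22,GJPS21,MS21}, and our search-tree implementation follows \cite{MS21}. Spectral thresholding by ridge regression is from \cite{FMMS16}. Our diagonal reweighting is in the spirit of multiplicative-weights solvers for the MaxCut relaxation \cite{AK16}, and the greedy choice of disjoint balls is standard in facility location \cite{MP03}. Our second lower bound construction adapts the overlapping distributions of \cite{DKS18}.

\subsection{Technical overview}

\paragraph{Random cuts.} We never reweight or duplicate a point. We split a cell of the data by a hyperplane, whose offset from the mean of the cell has density proportional to $|t|$. Follow the cell that contains $\mus$, and let $\beta$ be its fraction of the data. Suppose that, along the cut direction, $\beta$ times the variance of the cell is much larger than the variance of the inliers. Then the expected fraction of inliers lost is a small multiple of the expected decrease of $\sqrt\beta$. These losses telescope to a small constant, however many cuts are made. No norm appears in this argument.

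\paragraph{General norms.} We cut every cell along a direction of large variance until only copies of single points remain. Some node of the resulting tree holds most of the inliers and has small unnormalized covariance, so all of its large subsets have accurate means. We need not identify this node. We order the points by the leaves of the tree, and output the means of consecutive blocks.

\paragraph{Ky Fan error.} Let $k\approx1/\alpha$. We cut along all eigendirections above a threshold at once. If there are more than $k$ of them, the inlier variance averaged over them is at most $\norm\ms_k/k$. If there are fewer, the inliers are concentrated within those directions, and a ball in that subspace captures them. A smooth version of the threshold can be applied in nearly-linear time, with no $k$-PCA. We try all thresholds, and combine them in one metric so that the list stays short.

\section{Preliminaries}

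\subsection{Notation}

Matrices are bold, $\ip{\ma}{\mb}=\Tr(\ma^\top\mb)$, and PSD means positive semidefinite. For $k>d$ we set $\norm\ms_k=\Tr\ms$. The function $\Phi$ is monotone in the Loewner order, subadditive and homogeneous, and $\Phi(xx^\top)=\norm x^2$. We count real arithmetic operations. The notation $\tO$ hides polylogarithmic factors in $n$, $d$, the inverse failure probability $1/\delta$, and the parameter $R$ of Assumption~\ref{as:int}.

The dataset is $T=\{X_i\}_{i\in[n]}$, and we identify points with their indices. For a nonempty $N\subseteq T$, let $\mu(N)$ be its mean, and define its unnormalized covariance
\[\mm(N)=\frac1n\sum_{i\in N}(X_i-\mu(N))(X_i-\mu(N))^\top=\frac1{2n|N|}\sum_{i,j\in N}(X_i-X_j)(X_i-X_j)^\top.\]
Throughout, $\eps=1/800$, and $\ell=2r+1$ is the least odd integer with $\ell\ge8\ln(4d)$.

\subsection{Useful facts}

The first two facts follow from Cauchy--Schwarz and from Ky Fan's maximum principle.

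\begin{fact}\label{f:mean}
For nonempty $B\subseteq T$ and $v\in\R^d$, we have $(\mu(B)-v)(\mu(B)-v)^\top\preceq\frac1{|B|}\sum_{i\in B}(X_i-v)(X_i-v)^\top$. If $B\subseteq N$, then $\mm(B)\preceq\mm(N)$ and $(\mu(B)-\mu(N))(\mu(B)-\mu(N))^\top\preceq\frac n{|B|}\mm(N)$.
\end{fact}

\begin{fact}\label{f:kf}
If $0\preceq\my\preceq2\id$ and $\ms$ is PSD, then $\ip\my\ms\le\max(2,\Tr(\my)/k)\norm\ms_k$.
\end{fact}

\begin{fact}[\cite{Nes98}]\label{f:nes}
If $\my,\ms$ are PSD and $\my_{jj}\le a_j^2$ with $a_j\ge0$, then $\ip\my\ms\le\frac\pi2\max_{|v_j|\le a_j}v^\top\ms v$.
\end{fact}

\begin{fact}[\cite{LT76}]\label{f:lt}
For PSD $\me,\mh$, we have $\Tr((\me\mh\me)^\ell)\le\Tr(\me^{2\ell}\mh^\ell)$.
\end{fact}

We also need a form of Jensen's trace inequality.

\begin{lemma}\label{lem:jensen}
Let $f(x)=xg(x)$ be convex on $[0,\infty)$. If $0\preceq\mh'\preceq\mh$, then $\Tr f(\mh')\le\ip{g(\mh)}{\mh'}$.
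\end{lemma}
\begin{proof}
Write $\mh'=\mh^{1/2}\mc\mh^{1/2}$ with $0\preceq\mc\preceq\id$. Then $\mh'$ has the same spectrum as $\mc^{1/2}\mh\mc^{1/2}$. Let $e_j$ be an orthonormal eigenbasis of the latter, and $x_j=\mc^{1/2}e_j$. As $\norm{x_j}_2\le1$ and $f(0)=0$, Jensen's inequality gives $f(x_j^\top\mh x_j)\le x_j^\top f(\mh)x_j$. Summing, $\Tr f(\mh')\le\Tr(\mc f(\mh))=\ip{g(\mh)}{\mh'}$.
\end{proof}

\subsection{List-decodable mean estimation}

We work under a deterministic condition. The algorithm knows $m$, but not $S$, $\mus$ or $\ms$.

\begin{assumption}\label{as:S}
There is $S\subseteq T$ with $|S|=m$ and $\frac1m\sum_{i\in S}(X_i-\mus)(X_i-\mus)^\top\preceq\ms$. We set $k=\lceil n/m\rceil$, and call the points of $S$ inliers.
\end{assumption}

By \cite[Proposition 1.1]{CSV17}, among $s\ge d$ samples from a distribution with covariance at most $\id$, with probability $1-e^{-s/64}$ some subset of size at least $s/2$ has second moment at most $24\id$ about the true mean. Apply this after whitening on the range of the covariance. If $\alpha n\ge d+64\ln(1/\delta)$, then with probability $1-\delta$ Assumption~\ref{as:S} holds with $m=\lceil\alpha n/2\rceil$, and with $\ms$ equal to $48$ times the true covariance.

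The fast algorithms use one more assumption, which we remove in Section~\ref{ssec:pre}.

\begin{assumption}\label{as:int}
For a known $R$, all points have integer coordinates in $[-R,R]$, and $\id\preceq\ms\preceq R^2\id$.
\end{assumption}

\paragraph{Sketches.} A \emph{sketch} of $\my=\mb^\top\mb$ is $\ma=\boldsymbol\Omega\mb$, where $\boldsymbol\Omega$ is a fresh, normalized random sign matrix with $\tO(1)$ rows. With high probability, $\norm{\ma x}_2^2\in[0.95,1.05]\,x^\top\my x$ for polynomially many fixed $x$ \cite{Ach03}. We call $\ma$ \emph{accurate} if $\norm{\ma x}_2^2\in[0.9,1.1]\,x^\top\my x$ for all differences of data points, all standard basis vectors and all columns of $\ms^{1/2}$. In that case,
\[\ip\ata{\mm(N)}\in[0.9,1.1]\ip\my{\mm(N)}\ \text{ for all }N\subseteq T,\qquad\ip\ata\ms\le1.1\ip\my\ms.\]
We take enough rows that all sketches in one run are accurate with probability $0.99$. A run that exceeds its stated time bound is halted, and returns an arbitrary output of the stated size.

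\section{Random cuts: $\Cut$ and $\Split$}

\subsection{Safe cuts}

\begin{algorithm}[ht]
\caption{$\Cut(N,\ma)$}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $N\subseteq T$ and a matrix $\ma$ with $\ip\ata{\mm(N)}>0$
\STATE $z_i\gets\ma(X_i-\mu(N))$ for $i\in N$, and $I_j\gets[\min_iz_{ij},\max_iz_{ij}]$ for each row $j$
\STATE Draw $j$ and $t\in I_j$ with joint density $|t|/Z$, where $Z=\sum_j\int_{I_j}|t|\,dt$
\RETURN $\{i\in N:z_{ij}<t\}$ and $\{i\in N:z_{ij}\ge t\}$
\end{algorithmic}
\end{algorithm}

Both parts are nonempty almost surely. A \emph{cutting process} grows a binary tree of \emph{cells} from the root $T$. At each step it chooses a leaf $N$ and a matrix $\ma$, by any rule that depends on the past and on fresh randomness, and applies $\Cut(N,\ma)$. It may stop at any time. Each cut is a hyperplane in $\R^d$, so $\mus$ determines a path down the tree.

\begin{definition}
The cut of $N$ along $\ma$ is \emph{safe} if $\ip\ata\ms\le\eps^2\ip\ata{\mm(N)}$. We let $N^*$ be the first cell on the path of $\mus$ whose cut is unsafe, or the last cell on the path if there is none.
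\end{definition}

\begin{lemma}\label{lem:safe}
Under Assumption~\ref{as:S}, every cutting process satisfies $\E|S\setminus N^*|\le8\eps m$. Hence $|S\cap N^*|\ge0.9m$ with probability at least $0.9$.
\end{lemma}
\begin{proof}
Condition on the past, and consider a safe cut of a cell $N$ on the path. Let $N'$ be the next cell on the path, and put
\[\beta=\frac{|N|}n,\quad\beta'=\frac{|N'|}n,\quad V=\ip\ata{\mm(N)},\quad s^2=\ip\ata\ms\le\eps^2V.\]
Let $u$ be the projection of $\ma(\mus-\mu(N))$ onto the box $\prod_jI_j$. Then $\norm{z_i-u}_2\le\norm{\ma(X_i-\mus)}_2$ for $i\in N$. Almost surely, $i$ is separated from $\mus$ exactly when $t$ lies between $u_j$ and $z_{ij}$. For all real $a,b$,
\[\frac{(b-a)^2}4\le\Big|\int_a^b|t|\,dt\Big|\le|a|\,|b-a|+\frac{(b-a)^2}2.\]
Summing over $j$ gives
\begin{equation}\label{eq:sep}
\tfrac14\norm{z_i-u}_2^2\le Z\Pr[i\notin N']\le\norm u_2\norm{z_i-u}_2+\tfrac12\norm{z_i-u}_2^2.
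\end{equation}
Let $Q=\frac1n\sum_{i\in N}\norm{z_i-u}_2^2$. Since $\sum_iz_i=0$, we have $Q=V+\beta\norm u_2^2$. The lower bound in \eqref{eq:sep} yields
\[\E\big[\sqrt\beta-\sqrt{\beta'}\big]\ge\frac{\E[\beta-\beta']}{2\sqrt\beta}\ge\frac Q{8Z\sqrt\beta}.\]
Assumption~\ref{as:S} gives $\frac1m\sum_{i\in S\cap N}\norm{z_i-u}_2^2\le s^2$. So the upper bound in \eqref{eq:sep} and Cauchy--Schwarz yield
\[\frac{\E|S\cap(N\setminus N')|}m\le\frac{s\norm u_2+s^2/2}Z\le\frac{\eps\sqrt V\norm u_2+\eps V/2}Z\le\frac{\eps Q}{Z\sqrt\beta}.\]
The last step used $2\sqrt{\beta V}\norm u_2\le Q$ and $V\le Q/\sqrt\beta$. Thus $|S\setminus N|/m+8\eps\sqrt{|N|/n}$, stopped at $N^*$, is a supermartingale. It starts at $8\eps$ and makes fewer than $n$ steps. This proves the first claim, and Markov's inequality gives the second.
\end{proof}

\subsection{Many cuts with one sketch}

The procedure $\Split(N,\ma)$ starts from $N$. While some current piece $N'$ has $\ip\ata{\mm(N')}>\frac1{20}\ip\ata{\mm(N)}$, it applies $\Cut(N',\ma)$. Rescaling $\ma$ does not affect it.

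\begin{lemma}\label{lem:split}
Let $\ma$ be an accurate sketch of $\my$, with $\ip\my{\mm(N)}>0$. Then $\Split(N,\ma)$ takes time $\tO(|N|d)$. Every final piece $N'$ has $\ip\my{\mm(N')}\le\frac1{16}\ip\my{\mm(N)}$, and every piece $N'$ that is cut has
\[\frac{\ip\ata\ms}{\ip\ata{\mm(N')}}\le25\,\frac{\ip\my\ms}{\ip\my{\mm(N)}}.\]
\end{lemma}
\begin{proof}
Both inequalities follow from accuracy, as $16\le20\cdot\frac{0.9}{1.1}$ and $20\cdot\frac{1.1}{0.9}\le25$. For the runtime, compute all $\ma X_i$ once. Each piece stores the sums of $\ma X_i$ and $\norm{\ma X_i}_2^2$, and one balanced search tree with subtree sizes for each coordinate. Testing a piece and drawing a cut then cost $\tO(1)$. We perform a cut by moving the smaller side to new trees, at cost $\tO(1)$ per point. Each point moves at most $\log_2n$ times.
\end{proof}

\section{Estimation in every norm}

\subsection{Sorting the dataset}

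Call the cut of $N$ along $\ma$ \emph{$\kappa$-principal} if
\[\ip\ata\ms\,\Phi(\mm(N))\le\kappa\,\Phi(\ms)\,\ip\ata{\mm(N)}.\]
Call a tree \emph{complete} if every leaf $N$ has $\mm(N)=0$. Given a tree, order the points by reading the leaves from left to right. Divide this order into consecutive \emph{blocks} of size $b=\lceil m/20\rceil$, with the last block absorbing the remainder. There are at most $20k$ blocks.

\begin{proposition}\label{prop:blocks}
Suppose that with probability $0.99$, a cutting process builds a complete tree in which all cuts are $\kappa$-principal, where $\kappa\ge1$. Then there is a fixed $i_0\in S$ such that, with probability at least $\frac23$, the mean of the block containing $i_0$ is within $O(\sqrt{\kappa k\Phi(\ms)})$ of $\mus$.
\end{proposition}
\begin{proof}
With probability at least $0.89$, the event in the hypothesis holds and $|S\cap N^*|\ge0.9m$. Assume this. The cell $N^*$ is a leaf, or its cut is principal and unsafe. In both cases $\Phi(\mm(N^*))\le\kappa\Phi(\ms)/\eps^2$. By Fact~\ref{f:mean}, every $B\subseteq N^*$ with $|B|\ge m/20$ satisfies
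\[\norm{\mu(B)-\mu(N^*)}^2\le20k\kappa\Phi(\ms)/\eps^2.\]
This applies to $S\cap N^*$, whose mean is within $\sqrt{\Phi(\ms)/0.9}$ of $\mus$ by Fact~\ref{f:mean}. It also applies to every block inside $N^*$. So all of those blocks have accurate means.

The cell $N^*$ is an interval of the order. At most two blocks meet it without lying inside it, and they contain at most $3(b-1)<0.15m$ of its points. Hence at least $0.75m$ inliers lie in accurate blocks. Since $0.89\cdot0.75>\frac23$, averaging over $S$ gives $i_0$.
\end{proof}

\begin{definition}\label{def:oracle}
A \emph{$\kappa$-oracle} takes a PSD matrix $\mm$, and returns a PSD matrix $\my$ with $\ip\my\mm\ge\Phi(\mm)/\kappa$ and $\ip\my{\mm'}\le\Phi(\mm')$ for all PSD $\mm'$.
\end{definition}

A $\kappa$-approximate maximizer $v$ in the definition of $\Phi$ gives such an oracle, with $\my=vv^\top$. So does the $\kappa$-approximability assumption of \cite{SCV18}, after dividing the optimizer of their relaxation by $\kappa$. Given an oracle, cut each leaf with $\mm(N)\neq0$ along $\my^{1/2}$, where $\my$ is the answer for $\mm(N)$. This builds a complete tree of $\kappa$-principal cuts with fewer than $n$ calls.

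\subsection{Fast cuts for $\ell_p$ norms}

\begin{proposition}\label{prop:lp}
Let the norm be $\ell_p$ with $p\in[1,2]\cup\{\infty\}$. Under Assumption~\ref{as:int}, there is a cutting process that takes time $\tO(nd)$ and, with probability $0.99$, builds a complete tree of $O(1)$-principal cuts.
\end{proposition}
\begin{proof}
Assume that all sketches are accurate. Each leaf $N$ will have a potential $\gamma^\ell$ with $\gamma\ge\Phi(\mm(N))$, and initially $\gamma\le d^2R^2$. We describe a \emph{round}, which costs $\tO(|N|d)$, makes only $O(1)$-principal cuts, and leaves every resulting piece with a potential smaller by a constant factor. If $\mm(N)\ne0$, integrality gives $\Phi(\mm(N))\ge\max_j\mm(N)_{jj}\ge1/(2n)$. So each point takes part in $O(\ell\log(ndR))$ rounds before its cell has $\mm(N)=0$, and the proposition follows. Write $\mm=\mm(N)$, and $\mm'=\mm(N')$ for $N'\subseteq N$.

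\emph{The case $p=\infty$.} Here $\Phi(\mm)=\max_j\mm_{jj}$. Let $\gamma^\ell=\sum_j\mm_{jj}^\ell$, and run $\Split$ with a sketch of $\my=\operatorname{diag}((\mm_{jj}/\gamma)^{\ell-1})$. We have $\ip\my\mm=\gamma$. H\"older's inequality gives $\Tr\my\le d^{1/\ell}\le2$, so $\ip\my\ms\le2\Phi(\ms)$. By Lemma~\ref{lem:split} the cuts are $50$-principal, and each final piece has $\sum_j(\mm'_{jj})^\ell\le\gamma^{\ell-1}\ip\my{\mm'}\le\gamma^\ell/16$.

\emph{The case $1\le p\le2$.} Let $q$ be the dual exponent, and $\theta=2/q\in[0,1]$. We use the convention $0^0=1$. Each leaf carries a positive diagonal matrix $\md$ whose diagonal has $\ell_{1/(1-\theta)}$ norm at most $1$. Initially $\md=d^{\theta-1}\id$. Define
\[\mh=\md^{-1/2}\mm\md^{-1/2},\qquad\gamma^\ell=\Tr(\mh^\ell),\qquad\mg=(\mh/\gamma)^{\ell-1}.\]
H\"older's inequality gives $v^\top\md v\le\norm v_q^2$, so $\Phi(\mm)\le\norm\mh_{\rm op}\le\gamma$. Considering eigenvalues, we also have
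\begin{equation}\label{eq:G}
\ip\mg\mh=\gamma,\qquad1\le\Tr\mg\le2,\qquad\mg\preceq2(\mh/\gamma)^\ell+2^{1-\ell}\id.
\end{equation}
Take a sketch of $\mh^{\ell-1}$, and normalize its squared column norms to a probability vector $w$. By accuracy and \eqref{eq:G}, $w_j/2\le\mg_{jj}\le3w_j$. Let $C=3200$ and $J=\{j:w_j^{1-\theta}>C\md_{jj}\}$. Let $\mpi_J$ be the projection onto the coordinates in $J$, and $\mpi=\id-\mpi_J$. (For $p=2$, we always have $\md=\id$ and $J=\emptyset$.) There are two kinds of round.

If $\sum_{j\in J}w_j\ge0.01$, make no cut, and update
\[\md\gets\Big(\md+\frac1\ell\mpi_J\md\Big)\Big/\Big(1+\frac1{C\ell}\Big).\]
The diagonal of $\mpi_J\md$ has $\ell_{1/(1-\theta)}$ norm at most $1/C$ by the definition of $J$, so the constraint on $\md$ is preserved. Since $d2^{1-\ell}\le1/400$, \eqref{eq:G} gives $\Tr(\mpi_J(\mh/\gamma)^\ell)\ge\frac12(\frac1{200}-\frac1{400})=\frac1{800}$. Before the division, the update replaces $\mh$ by $\me\mh\me$, where $\me$ is diagonal and $\me^{2\ell}\preceq\id-\frac12\mpi_J$. By Fact~\ref{f:lt}, the whole update multiplies the potential by at most $(1-\frac1{1600})e^{1/C}\le e^{-1/3200}$.

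Otherwise, run $\Split$ with a sketch of $\my=\md^{-1/2}\mpi\mg\mpi\md^{-1/2}$, and let all pieces inherit $\md$. We have $\my_{jj}\le3Cw_j^\theta$ for all $j$. Any $v$ with $|v_j|\le w_j^{\theta/2}$ has $\norm v_q\le1$, so Fact~\ref{f:nes} gives $\ip\my\ms\le5C\Phi(\ms)$. Put $\mh'=\md^{-1/2}\mm'\md^{-1/2}\preceq\mh$. From $\mg\preceq2\mpi\mg\mpi+2\mpi_J\mg\mpi_J$ and $\Tr(\mpi_J\mg)\le0.03$, we get
\begin{equation}\label{eq:GH}
\ip\mg{\mh'}\le2\ip\my{\mm'}+0.06\gamma.
\end{equation}
Taking $N'=N$ shows $\ip\my\mm\ge0.47\gamma$. Since $\gamma\ge\Phi(\mm)\ge\Phi(\mm')$, Lemma~\ref{lem:split} shows that all cuts are $O(1)$-principal. Also $\ip\my\mm\le\gamma\Tr\mg\le2\gamma$, so final pieces have $\ip\my{\mm'}\le\gamma/8$. Lemma~\ref{lem:jensen} with $f(x)=x^\ell$, together with \eqref{eq:GH}, now gives $\Tr(\mh'^\ell)\le\gamma^{\ell-1}\ip\mg{\mh'}\le\gamma^\ell/2$.

Each row of a sketch needs $r$ multiplications by $\mh$, at cost $O(|N|d)$ each. Sketches are needed only up to scale, so $\gamma$ is never computed.
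\end{proof}

\section{Ky Fan error in nearly-linear time: $\KFC$}

In this section the norm is Euclidean and $\tau=\norm\ms_k$. We assume Assumptions~\ref{as:S} and~\ref{as:int}, and that $k=O(d)$ and $m=\Omega(d)$.

\subsection{A smooth spectral threshold}

Let $\phi(u)=\E\max(2\xi/\ell-1,0)$, where $\xi$ is binomial with parameters $\ell$ and $u$. Define
\[f(x)=(1+x)\,\phi\Big(\frac x{1+x}\Big)+\frac xd,\qquad g(x)=\frac{f(x)}x.\]
Expanding, with $c_j=\binom\ell j\max(2j/\ell-1,0)$,
\begin{equation}\label{eq:g}
g(x)=\frac1d+(1+x)^{-2r}\sum_{j=1}^\ell c_jx^{j-1}.
\end{equation}

\begin{lemma}\label{lem:f}
The function $f$ is convex on $[0,\infty)$, and for all $x\ge0$,
\[\tfrac1d\le g(x)\le2,\qquad f(x)\ge x-1,\qquad g(x)\le3f(x)+\tfrac2d,\qquad1\le2g(x)+\tfrac3{1+x}.\]
\end{lemma}
\begin{proof}
The function $\phi$ is the Bernstein polynomial of a convex function, so it is convex. Hence so is its perspective $t\phi(x/t)$, and so is $f$. The first two bounds follow from $\max(2u-1,0)\le\phi(u)\le u$. The third is clear for $x\ge\frac13$. For $x\le\frac13$, convexity and Hoeffding's inequality give $g(x)\le g(\frac13)=4\phi(\frac14)+\frac1d\le4e^{-\ell/8}+\frac1d\le\frac2d$. The fourth is clear for $x\le2$, and for $x\ge2$ we have $g(x)\ge1-\frac1x\ge\frac12$.
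\end{proof}

\begin{lemma}\label{lem:solve}
Let $\mh=\mm(N)/\gamma$, with $\Tr\mh=O(|N|)$. With high probability, an accurate sketch of $g(\mh)$ can be computed in time $\tO(|N|d)$.
\end{lemma}
\begin{proof}
Write $\mh=\mz^\top\mz$, where $\mz$ has $|N|$ rows. We have $(\id+\mh)^{-1}v=v-\mz^\top y$, where $(\id+\mz\mz^\top)y=\mz v$. For a positive definite system with matrix $\mc$, each step of randomized coordinate descent multiplies the expected squared $\mc$-norm error by at most $1-\lambda_{\min}(\mc)/\Tr\mc$ \cite{LL10}. Here this factor is $1-\Omega(1/|N|)$, and a step costs $O(d)$ if we maintain $\mz^\top y$. So we can apply $(\id+\mh)^{-1}$ with relative error and failure probability $\eta$ in time $O(|N|d\log(n/\eta))$.

Let $\mz_j=\mh^{(j-1)/2}$ for odd $j$, and $\mz_j=\mz\mh^{(j-2)/2}$ for even $j$. By \eqref{eq:g}, $g(\mh)=\mb^\top\mb$, where $\mb$ stacks $\id/\sqrt d$ and the matrices $\sqrt{c_j}\mz_j(\id+\mh)^{-r}$. Each row of $\boldsymbol\Omega\mb$ needs $O(\ell^2)$ products with $\mz$ or $\mz^\top$, followed by $r$ solves. All intermediate vectors have norm $(nd)^{O(\ell)}$. Taking $\eta=(nd)^{-\Theta(\ell)}$ therefore gives $\boldsymbol\Omega\mb$ up to operator norm error $0.01/\sqrt d$. Since $g(\mh)\succeq\id/d$, the computed sketch is accurate.
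\end{proof}

\subsection{Analysis of $\KFC$}

Algorithm~\ref{alg:kf} refines the tree at decreasing scales $\gamma_s$. A cell finished at scale $s$ lies inside a cell finished at each earlier scale $s'$. Let $\ma_{s'}$ be the sketch stored for that earlier cell. For $i,j$ in a common cell finished at scale $s$, define
\[\dist_s(i,j)^2=\sum_{s'\le s}\frac{\norm{\ma_{s'}(X_i-X_j)}_2^2}{k\gamma_{s'}},\]
and let $\dist_s(i,j)=\infty$ for all other pairs. This is a pseudometric on each finished cell, and it is nondecreasing in $s$. Let $B(i,s)=\{j:\dist_s(i,j)\le1\}$.

\begin{algorithm}[ht]
\caption{$\KFC(T,m)$}\label{alg:kf}
\begin{algorithmic}[1]
\STATE $K\gets150/\eps^2$; $\gamma_s\gets2^{-s}KdR^2$; $\bar s\gets$ the first $s$ with $\gamma_s\le1/k$
\FOR{$s=0,1,\dots,\bar s$}
\WHILE{some leaf $N$ with $|N|\ge m/2$ is not finished at scale $s$}
\STATE $\mh\gets\mm(N)/\gamma_s$; $\ma\gets$ a sketch of $g(\mh)$
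\STATE \textbf{if} $\ip\ata\mh\le k$ \textbf{then} mark $N$ finished at scale $s$ and store $\ma$, \textbf{else} $\Split(N,\ma)$
\ENDWHILE
\ENDFOR
\STATE Draw $3k$ centers independently and uniformly from $T$
\FOR{$s=\bar s,\dots,0$ and each center $i$}
\STATE Keep $B(i,s)$ if it has at least $m/2$ points and meets no ball kept earlier
\ENDFOR
\RETURN the means of the kept balls
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:kf}
$\KFC$ takes time $\tO(nd)$ and returns at most $2k$ vectors. With probability at least $\frac23$, one of them is within $O(\sqrt\tau)$ of $\mus$.
\end{proposition}
\begin{proof}
The kept balls are disjoint, so there are at most $2k$ of them. Assume that all sketches are accurate. For a cell treated at scale $s$, write $\my=g(\mh)$ and $F=\Tr f(\mh)=\ip\my\mh$. Lemma~\ref{lem:f} gives $\Tr\my\le3F+2$. We record what happens in the two cases of Line 5.
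\begin{itemize}
\item If the cell is finished, then $F\le k/0.9$ and $\Tr\my\le6k$. By Fact~\ref{f:kf}, $\ip\ata\ms\le7\tau$.
\item If the cell is split, then $F\ge k/1.1$ and $\Tr\my\le6F$. By Fact~\ref{f:kf}, $\ip\my\ms\le6F\tau/k$. Since $\ip\my{\mm(N)}=\gamma_sF$, Lemma~\ref{lem:split} shows that its cuts are safe whenever $\gamma_s\ge K\tau/k$. By Lemmas~\ref{lem:jensen} and~\ref{lem:split}, each final piece has potential at most $F/16$.
\end{itemize}

\emph{Complexity guarantee.} At scale $0$ we have $\Tr\mh\le1$. A cell $N$ treated at scale $s\ge1$ lies in a cell finished at scale $s-1$, so $\Tr f(\mh/2)\le2k$ by Lemma~\ref{lem:jensen}. As $f(x)\ge x-1$ and $\mh$ has rank at most $|N|$, we get $\Tr\mh\le4k+2|N|$. This is $O(|N|)$, because $|N|\ge m/2=\Omega(k)$. So Lemma~\ref{lem:solve} applies. Moreover $F\le2\Tr\mh=O(n)$, so each point takes part in $O(\log n)$ calls to $\Split$ per scale. There are $\tO(1)$ scales, and the tree costs $\tO(nd)$. Once the sketched points are stored, each distance costs $\tO(1)$. The balls and their means cost $\tO(nk+nd)=\tO(nd)$.

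\emph{Correctness guarantee.} By Assumption~\ref{as:int} there is a scale $s^*$ such that $\gamma=\gamma_{s^*}$ lies in $[K\tau/k,2K\tau/k)$. All cuts at scales up to $s^*$ are safe. Assume the event of Lemma~\ref{lem:safe}. Then $N^*$ is large enough that neither it nor an ancestor is skipped in Line 3. Hence it lies in a cell $N$ finished at scale $s^*$. The sketches $\ma_0,\dots,\ma_{s^*}$ associated with $N$ satisfy
\[\frac1m\sum_{i\in S}\sum_{s\le s^*}\frac{\norm{\ma_s(X_i-\mus)}_2^2}{k\gamma_s}\le\sum_{s\le s^*}\frac{7\tau}{k\gamma_s}\le\frac{14}K\le\frac1{40}.\]
By Markov's inequality, the inner sum exceeds $\frac14$ for at most $0.1m$ inliers. So there is $S'\subseteq S\cap N$ with $|S'|\ge0.8m$ and $\dist_{s^*}$-diameter at most $1$. With probability at least $1-e^{-2.4}>0.9$, some center $i$ lies in $S'$. Assume this too. Altogether we have excluded events of probability at most $0.21$.

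The ball $B(i,s^*)$ contains $S'$. It is kept, or it meets a ball kept earlier. In both cases it meets a kept ball $B=B(i',s')$ with $s'\ge s^*$. Cells are nested, so $B\subseteq N$. Since $\dist_{s^*}\le\dist_{s'}$, the triangle inequality gives $\dist_{s^*}(a,b)\le2+1+1$ for all $a\in B$ and $b\in S'$.

Let $e=\mu(B)-\mu(S')$ and $\mh=\mm(N)/\gamma$. The vector $e$ is an average of differences $X_a-X_b$, so accuracy and convexity give
\[e^\top g(\mh)e\le16k\gamma/0.9\le18k\gamma.\]
Both $B$ and $S'$ are subsets of $N$ of size at least $m/2$. Fact~\ref{f:mean} gives $ee^\top\preceq8k\gamma\mh$, and hence $e^\top(\id+\mh)^{-1}e\le8k\gamma$. By the last inequality of Lemma~\ref{lem:f},
\[\norm e_2^2\le2\cdot18k\gamma+3\cdot8k\gamma\le120K\tau.\]
Finally, $\norm{\mu(S')-\mus}_2^2\le\norm\ms_{\rm op}/0.8\le2\tau$ by Fact~\ref{f:mean}.
\end{proof}

\section{Cleanup}

\subsection{Merging independent runs}

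\begin{lemma}\label{lem:merge}
Let $U$ be the disjoint union of $Q$ lists of at most $L$ vectors each, and $h=\lfloor Q/2\rfloor+1$. Suppose we are given subsets $W\subseteq U$, called windows, each of size at least $h$. Using $\sum_W|W|^2$ distance evaluations and sorting, we can select at most $2L$ vectors with the following property. If some window has $h$ elements within distance $\rho$ of $\mus$, then a selected vector is within $5\rho$ of $\mus$.
\end{lemma}
\begin{proof}
For each $W$ and $c\in W$, form the ball consisting of the $h$ elements of $W$ nearest to $c$. Scan the balls by increasing radius, keeping each one that is disjoint from those already kept, and output their centers. At most $|U|/h\le2L$ are kept. Under the hypothesis, some ball has radius at most $2\rho$ and center within $\rho$ of $\mus$. It meets a kept ball of no larger radius, whose center is within $5\rho$ of $\mus$.
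\end{proof}

\subsection{Bounding the aspect ratio}\label{ssec:pre}

Let the norm be $\ell_p$. The \emph{target error} $\rho$ of an instance is either $\sqrt{k\Phi(\ms)}$ or, for $p=2$, $\sqrt{\norm\ms_k}$. The next lemma covers both choices. It extends the preprocessing of \cite{DKKLT21} to an unknown scale.

\begin{lemma}\label{lem:pre}
Let $b=\lceil m/8\rceil$. In time $\tO(nd)$ we can select at most $8k$ points, and disjoint sets $T_j\subseteq T$ of size at least $b$, each translated, rescaled and rounded. With probability $1-\delta$, one of the following holds.
\begin{enumerate}
\item A selected point is within $O(\rho)$ of $\mus$.
\item Some $T_j$ satisfies Assumptions~\ref{as:S} and~\ref{as:int} with $b$ inliers and $R=\operatorname{poly}(n,d,1/\delta)$. In the original coordinates, its target error is $O(\rho)$ and its target mean is within $\rho$ of $\mus$.
\end{enumerate}
The parameters $k_j=\lceil|T_j|/b\rceil$ satisfy $k_j\le8k$ and $\sum_jk_j\le16k$.
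\end{lemma}
\begin{proof}
By Fact~\ref{f:mean}, we may replace $\mus$ and $\ms$ by the mean and covariance of $S$. This moves $\mus$ by at most $\rho$ and does not increase $\rho$. Let $\Delta$ be the Euclidean diameter of $S$. Then $\ms\preceq\Delta^2\id$. Also $(X_i-X_j)(X_i-X_j)^\top\preceq2m\ms$ for $i,j\in S$, so $\rho^2\ge\Phi(\ms)\ge\Delta^2/(2nd)$.

Let $z_i$ be the inner product of $X_i$ with a standard Gaussian vector, and $P=\lceil4n^2d/\delta\rceil$. By a union bound, with probability $1-\delta$ all pairs satisfy
\[\norm{X_i-X_j}_2/P\le|z_i-z_j|\le P\norm{X_i-X_j}_2.\]
Sort by $z_i$, and form at most $8k$ consecutive groups of size $b$, the last possibly smaller. Select one point from each group. The \emph{width} of a group is the length of its range of $z$. In a group of positive width, give point $i$ the label $(\eta,\lfloor z_i/(P^3\eta)\rfloor)$, where $\eta$ is the least integer power of $P^3$ that is at least the width. The sets $T_j$ are the label classes with at least $b$ points, which gives the bounds on $k_j$. Each has Euclidean diameter at most $P^4\eta$. Move one of its points to the origin, divide by $\zeta=\eta/P^7$, and round to integers. The coordinates are then bounded by $R=P^{11}$.

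The inliers span a range of $z$ of length at most $P\Delta$. So at most two groups of width above $P\Delta$ meet $S$, and each has at most $b-1<m/8$ inliers. Call a group \emph{narrow} if its width is at most $\Delta/P^2$. A narrow group has $\ell_p$ diameter at most $\sqrt d\Delta/P\le\rho$.

Suppose that narrow groups contain at least $m/4$ inliers. For each group $G$ meeting $S$, let $e_G=\mu(G\cap S)-\mus$. By Fact~\ref{f:mean}, $\sum_G\frac{|G\cap S|}me_Ge_G^\top\preceq\ms$, and this sum has at most $8k$ terms. Applying $\Phi$ to each term, or taking the trace for the Ky Fan target, gives $\sum_G\frac{|G\cap S|}m\norm{e_G}^2\le8\rho^2$. So some narrow group has $\norm{e_G}^2\le32\rho^2$, and the first conclusion holds.

Otherwise, at least $m/2$ inliers lie in groups with widths in $(\Delta/P^2,P\Delta]$. These widths give at most two values of $\eta$, both in $(\Delta/P^2,P^4\Delta)$. As $P^3\eta>P\Delta$, these inliers have at most four labels. So some $T_j$ contains $b$ of them, and its $\zeta$ lies in $(\Delta/P^9,\Delta/P^3)$. After rounding, their second moment about $\mus$ is at most $\ms'=16\ms+d\zeta^2\id$ in the original units. We have $\id\preceq\ms'/\zeta^2\preceq R^2\id$. The added term has both $\Phi$-value and trace at most $d^2\zeta^2\le\Phi(\ms)$. Since $k_j\le8k$, the new target error is $O(\rho)$.
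\end{proof}

\subsection{Putting it all together}

\begin{theorem}\label{thm:euclid}
Suppose Assumption~\ref{as:S} holds with $m=\Omega(d)$. Given $T$, $m$ and $\delta$, we can compute $O(k)$ vectors in time $\tO(nd+k^2)$, such that with probability $1-\delta$ one of them is within Euclidean distance $O(\sqrt{\norm\ms_k})$ of $\mus$.
\end{theorem}
\begin{proof}
Let $Q=\Theta(\log(2/\delta))$. By Hoeffding's inequality, if $Q$ independent runs each succeed with probability $\frac23$, then more than half succeed with probability $1-\delta/2$.

Suppose $k\le d$. Apply Lemma~\ref{lem:pre} with failure probability $\delta/2$. On each $T_j$, run $\KFC$ $Q$ times, and apply Lemma~\ref{lem:merge} with the single window $U$ (if $|U|\le Q/2$, return nothing). Output all results in the original coordinates, together with the selected points. The list has size $O(k+\sum_jk_j)=O(k)$, and Proposition~\ref{prop:kf} gives the error bound. The runs cost $\tO(\sum_j|T_j|d)$. Merging costs $\tO(k^2d)=\tO(nd)$, because $k^2\le kd=O(n)$.

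Suppose $k>d$, so that $\norm\ms_k=\Tr\ms$. At least half of $S$ is within $\sqrt{2\Tr\ms}$ of $\mus$. A list of $4k$ uniform samples from $T$ contains such a point with probability at least $1-e^{-2}>\frac23$. Merge $Q$ such lists with the single window $U$. We measure distances after a sketch of $\id$, which with probability $1-\delta/2$ preserves all distances in $U\cup\{\mus\}$ up to a constant factor. This costs $\tO(kd+k^2)$.
\end{proof}

\begin{theorem}\label{thm:norm}
Suppose Assumption~\ref{as:S} holds. Given $T$, $m$ and $\delta$, we can compute $O(k)$ vectors, one of which with probability $1-\delta$ has the following error.
\begin{enumerate}
\item In any norm that can be evaluated and has a $\kappa$-oracle, the error is $O(\sqrt{\kappa k\Phi(\ms)})$. The algorithm takes polynomial time and makes $O(n\log(2/\delta))$ calls to the $\kappa$-oracle.
\item In $\ell_p$ with $p\in[1,2]\cup\{\infty\}$, the error is $O(\sqrt{k\Phi(\ms)})$ and the time is $\tO(nd)$.
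\end{enumerate}
\end{theorem}
\begin{proof}
For the first part, build $Q=\Theta(\log(2/\delta))$ independent trees as described after Definition~\ref{def:oracle}. Each gives a list of at most $20k$ block means. For each point $i$, let $W_i$ consist of the means of the $Q$ blocks that contain $i$. By Proposition~\ref{prop:blocks} and Hoeffding's inequality, more than half of $W_{i_0}$ is accurate with probability $1-\delta/2$. Apply Lemma~\ref{lem:merge} to these windows, using $nQ^2$ norm evaluations.

For the second part, apply Lemma~\ref{lem:pre} with failure probability $\delta/2$. Run the same procedure on each $T_j$ with the trees of Proposition~\ref{prop:lp}, and add the selected points. The list has size $O(k)$, and the time is $\tO(nd)$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{The Ky Fan error is necessary for every covariance}

\begin{theorem}\label{thm:lower}
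For every $C\ge1$ there is $c>0$ such that the following holds. Fix any PSD $\ms$, any $\alpha\in(0,\frac12]$, and any $n$ with $\alpha n$ an integer. Let $k=\lceil1/\alpha\rceil$. Every algorithm with list size at most $C/\alpha$ has error at least $c\sqrt{\norm\ms_k}$ with probability at least $\frac12$, on some instance whose $\alpha n$ inliers are drawn independently from a distribution with covariance at most $\ms$.
\end{theorem}
\begin{proof}
Assume that $\ms\ne0$ is diagonal with entries $\lambda_1\ge\lambda_2\ge\cdots$, and set $\lambda_j=0$ for $j>d$. A \emph{$\Delta$-family} consists of $q$ distributions with covariance at most $\ms$ and means pairwise at least $\Delta$ apart. They must all be dominated by one measure of total mass $a$, where $a\le1/\alpha$ and $q\ge8Ca$.

\emph{A $\Delta$-family forces error $\Delta/2$.} Take $\lfloor1/(\alpha a)\rfloor\ge1/(2\alpha a)$ distant translates of the family. We get at least $4C/\alpha$ distributions with $\Delta$-separated means. Each such $\cD$ satisfies $\alpha\cD\le\nu$, for a common probability measure $\nu$. Choose $\cD$ uniformly, and draw $n$ points from $\nu=\alpha\cD+(1-\alpha)\cD'$. The data are independent of $\cD$, so the list has error less than $\Delta/2$ with probability at most $\frac14$. The binomial distribution has median $\alpha n$, so with probability at least $\frac12$, at least $\alpha n$ points come from $\cD$. Conditioned on this event the instance is legal, and the success probability is at most $\frac12$.

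Let $h=\lceil16C\rceil$ and $t=\min(d,1+\lfloor\log_h\frac1{2\alpha}\rfloor)$. Write $\norm\ms_k=\tau_1+\tau_2$, where $\tau_1=\sum_{j\le t}\lambda_j$.

\emph{The top $t$ eigenvalues.} For $\theta\in\{\frac1h,\frac2h,\dots,1\}^t$, define $\cD_\theta$ as follows. Choose $j\le t$ with probability $\lambda_j/\tau_1$. Replace coordinate $j$ of $\theta$ by a Bernoulli variable with mean $\theta_j$, and multiply the vector by $\sqrt{\tau_1}$. The mean is $\sqrt{\tau_1}\theta$, and the covariance is $\operatorname{diag}(\lambda_j\theta_j(1-\theta_j))\preceq\ms$. To dominate all of them, place mass $\lambda_j/\tau_1$ for each $j$, each Bernoulli value, and each setting of the other $t-1$ coordinates. The total is $a=2h^{t-1}\le1/\alpha$, and $q=h^t\ge8Ca$. This is a $(\sqrt{\tau_1}/h)$-family, which proves the theorem if $\tau_2\le48\tau_1\ln h$.

\emph{The remaining eigenvalues.} Suppose $\tau_2>48\tau_1\ln h$. Then $t<d$, so $h^t>1/(2\alpha)$. Let $a=\lfloor1/\alpha\rfloor\ge2$ and $q=ha$, so that $k\le q\le h^{3t}$. Draw vectors $y_1,\dots,y_q$ with independent uniform coordinates $\pm\sqrt{\lambda_j}$ for $j\le k$, and zeros elsewhere. For $j>t$ we have $\lambda_j\le\tau_1/t$. So Hoeffding's inequality gives, for $i\ne i'$,
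\[\Pr\big[\norm{y_i-y_{i'}}_2^2<\tau_2\big]\le\exp\Big(-\frac{t\tau_2}{8\tau_1}\Big)\le q^{-2}.\]
For a universal $C_0$, a $q\times k$ random sign matrix has operator norm at most $C_0\sqrt q$ with probability at least $\frac12$ \cite[Theorem 4.4.5]{Ver18}. Hence we may fix vectors that are pairwise at least $\sqrt{\tau_2}$ apart and satisfy $\frac1q\sum_iy_iy_i^\top\preceq C_0^2\ms$.

Let $I$ be a uniform $h$-element subset of $[q]$, and $X=\frac1{C_0\sqrt h}\sum_{i\in I}y_i$. Let $\cD_i$ be the law of $X$ given $i\in I$. This event has probability $1/a$, so $a$ times the law of $X$ dominates every $\cD_i$. Sampling without replacement does not increase the variance of a sum, so $\cD_i$ has covariance at most $\frac{h-1}{C_0^2h(q-1)}\sum_{i'}y_{i'}y_{i'}^\top\preceq\ms$. Its mean is $\frac{q-h}{q-1}\cdot\frac{y_i}{C_0\sqrt h}$ plus a vector independent of $i$. Since $q\ge2h$, this is a $\Delta$-family with $\Delta=\sqrt{\tau_2}/(2C_0\sqrt h)$. Finally, $\tau_2\ge\frac12\norm\ms_k$.
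\end{proof}

By Dvoretzky's theorem, every norm of sufficiently large dimension is within a factor $2$ of a Euclidean norm on some $k$-dimensional subspace. The proof above uses only the separation of the means. Running it in that subspace with $\ms=\sigma^2\id$ shows that the rate $\sigma/\sqrt\alpha$ of Theorem~\ref{thm:inf2} is optimal in every such norm.

\subsection{Evaluating the norm is not enough}

\begin{proposition}
Let $d>16$. Suppose an algorithm accesses the norm only by evaluating it, and that its number of evaluations plus its list size is at most $Q$. There is an instance of Assumption~\ref{as:S} with $k=2$ and $\Phi(\ms)=1$ on which it attains error $d^{1/4}/4$ with probability at most $2Qe^{-\sqrt d/2}$.
\end{proposition}
\begin{proof}
Let $T=\{\pm\sqrt de_j:j\in[d]\}$. For uniform $s\in\{\pm1\}^d$, let $S=\{s_j\sqrt de_j\}$, so that $\mus=s/\sqrt d$ and $\ms=\id-\mus(\mus)^\top$. Use the norm $\norm x=\max(\norm x_2,d^{1/4}|\ip\mus x|)$. Its dual ball is the convex hull of the Euclidean ball and $\pm d^{1/4}\mus$, so $\Phi(\ms)=1$.

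Call $x$ \emph{revealing} if $\norm x>\norm x_2$. By Hoeffding's inequality, a fixed $x$ is revealing with probability at most $2e^{-\sqrt d/2}$. If $\norm{x-\mus}\le d^{1/4}/4$, then $\ip\mus x\ge\frac34$ and $\norm x_2\le1+d^{1/4}/4<\frac34d^{1/4}$, so $x$ is revealing. Until its first revealing query, the algorithm behaves as it does on the Euclidean norm, independently of $s$. A union bound over the queries and outputs of that execution completes the proof.
\end{proof}

\end{document}
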